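\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}

\title{The sharp range of triviality for homomorphisms
from $\Out(F_n)$ to $\Out(F_m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n \ge 12$ we show that there is a homomorphism
$\Out(F_n) \to \Out(F_m)$ whose image has more than two elements if
and only if $m = n$ or $m \ge 2^n - 2$. Earlier work excluded such
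homomorphisms for $m \ne n$ in a range quadratic in $n$. It follows
that, for even $n$, the least $m > n$ for which $\Out(F_n)$ embeds in
$\Out(F_m)$ is within a factor $n$ of $2^n$. We also show that
transvections act unipotently in every complex representation of
$\Aut(F_n)$ of dimension less than $2^n - 2$.
\end{abstract}

\section{Introduction and Statement of Results}

Let $F_n$ be the free group of rank $n$, and let $\Out(F_n)$ be the
quotient of $\Aut(F_n)$ by the inner automorphisms. This group plays
for a finite graph the role that the mapping class group plays for a
surface (the survey of Bridson and Vogtmann \cite{BV2} describes the
analogy). Our subject is the existence of homomorphisms from
$\Out(F_n)$ to $\Out(F_m)$.

The determinant of the action on $H_1(F_n;\Z)$ maps $\Out(F_n)$ onto
$\Z/2$, so images of order two always occur. A larger image comes from
the action on $H_1(F_n;\Z/2)$. The group $GL(n,\Z/2)$ permutes the
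$2^n-1$ non-zero vectors, and so it acts on the graph with two vertices
joined by $2^n-1$ edges. This graph has rank $2^n-2$. Our main result
is that no smaller rank will do, other than $n$ itself.

\begin{thm}\label{thm:main}
Suppose that $n \ge 12$. There is a homomorphism
$\phi: \Out(F_n) \to \Out(F_m)$ whose image has more than two elements
if and only if $m = n$ or $m \ge 2^n - 2$.
\end{thm}

The first result in this direction is due to Khramtsov \cite{Kh}, who
showed that $\Out(F_n)$ does not embed in $\Out(F_{n+1})$ for $n>1$.
Bridson and Vogtmann proved that the image has order at most two if
$n \ge 3$ and $m<n$ \cite{BV1}, and also if $n > 8$ and
$n < m \le 2n-2$, with $2n$ in place of $2n-2$ for even $n$
\cite{BV3}. Kielak \cite{Ki} obtained the same conclusion for
$n \ge 6$, $m \ne n$ and $m < \binom{n}{2}$. We know of no earlier
bound that grows faster than quadratically. For the parallel question
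about mapping class groups see Aramayona and Souto \cite{AS} and De
Pool \cite{DP}.

Bridson and Vogtmann \cite{BV2} asked for the least $m>n$ such that
$\Out(F_n)$ embeds in $\Out(F_m)$. Denote it by $m(n)$. Embeddings were
first constructed by Bogopol'skii and Puga \cite{BP}, and by
\cite{BV3} there is one for $m = r^n(n-1)+1$ whenever $r>1$ is coprime
to $n-1$. Theorem~\ref{thm:main} shows that the exponential size of
these examples cannot be avoided.

\begin{cor}\label{cor:embed}
If $n \ge 12$ then $m(n) \ge 2^n-2$. If in addition $n$ is even, then
\[
2^n - 2 \le m(n) \le 2^n(n-1)+1 .
\]
\end{cor}

\begin{proof}
The lower bound follows from Theorem~\ref{thm:main}. For even $n$ we
may take $r = 2$ in the result just quoted.
\end{proof}

The proof of Theorem~\ref{thm:main} begins with the action of
$\Out(F_n)$ on $H_1(F_m;\C)$. A {\em transvection} is an automorphism
of $F_n$ that multiplies one basis element by another and fixes the
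remaining basis elements.

\begin{thm}\label{thm:unip}
Suppose that $n \ge 12$ and that $V$ is a complex representation of
$\Aut(F_n)$ with $\dim V < 2^n-2$. Then every transvection acts
unipotently on $V$.
\end{thm}

This bound is also sharp, since transvections act with order two on
the homology of the graph described above.

Our use of commuting subgroups draws on the work of Franks and Handel \cite{FH} on
mapping class groups. They control a low dimensional representation by
letting the elements that commute with a Dehn twist act on its
eigenspaces. For actions on the torus they then pass from homology to
the action itself by means of a finite subgroup. Here transvections
are the analogues of Dehn twists. We study their joint eigenspaces in
Section~\ref{sec:linear}. In Section~\ref{sec:homology} we play two
commuting subgroups against each other, using the description of
abelian subgroups of $\Out(F_m)$ due to Feighn and Handel \cite{FeH}.
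A finite subgroup completes the proof in Section~\ref{sec:graphs}. Two
further tools come from earlier work on $\Out(F_n)$. These are the
eigenspace decomposition for the inversions of basis elements
\cite{PR,Ki}, and the action on graphs of a finite subgroup containing
the alternating group $A_{n+1}$ \cite{BV3,Ki}.

\begin{remark}
The homomorphisms that show Theorem~\ref{thm:main} to be sharp have
finite image. We do not determine the exact value of $m(n)$.
\end{remark}

\section{Conjugacy and a Criterion for Triviality}

This section collects the elementary facts about $\Aut(F_n)$ that are
used later. Fix a basis $x_1,\dots,x_n$ of $F_n$. Automorphisms are
composed as functions. For $i \ne j$ define
\[
\rho_{ij}: x_i \mapsto x_ix_j, \qquad
\lambda_{ij}: x_i \mapsto x_jx_i, \qquad
\eps_i: x_i \mapsto x_i^{-1}, \qquad
\sigma_{ij}: x_i \leftrightarrow x_j,
\]
where the other basis elements are fixed. The $\eps_i$ and
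$\sigma_{ij}$ generate the group $W_n$ of signed permutations. By
Nielsen's theorem $\Aut(F_n)$ is generated by $W_n$ and $\rho_{12}$.
The transvections $\rho_{ij}$ and $\lambda_{ij}$ are all conjugate
under $W_n$, and they generate the index two subgroup $\SAut(F_n)$ of
automorphisms of determinant one. We put $W_n^+ = W_n \cap \SAut(F_n)$.

\begin{lemma}\label{lem:relations}
The following hold in $\Aut(F_n)$.
\begin{enumerate}
\item $\eps_2\rho_{12}\eps_2 = \rho_{12}^{-1}$, and $\rho_{12}\eps_2$
is conjugate to $\sigma_{12}$.
\item $\eps_1\eps_2 = (\rho_{12}\rho_{21}^{-1}\lambda_{12})^2$.
\item If $i,j,k$ are distinct then $\rho_{ij}$ commutes with
$\lambda_{ik}$, and
\[
\rho_{ij}^{-1}\rho_{jk}\rho_{ij} = \rho_{ik}\rho_{jk}, \qquad
\lambda_{ij}^{-1}\lambda_{jk}\lambda_{ij} = \lambda_{ik}\lambda_{jk}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The identities are checked on the basis. The automorphism
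$\rho_{12}\eps_2$ interchanges the first two elements of the basis
$x_1, x_1x_2, x_3, \dots, x_n$ and fixes the others, so it is conjugate
to $\sigma_{12}$.
\end{proof}

For $t = (p_k,q_k)_{2 \le k \le n} \in \Z^{2n-2}$ define
$\alpha_t \in \Aut(F_n)$ by
\[
\alpha_t(x_1) = x_1, \qquad
\alpha_t(x_k) = x_1^{p_k}\, x_k\, x_1^{-q_k} \quad (k \ge 2).
\]
Then $\alpha_t = \prod_k \lambda_{k1}^{p_k}\rho_{k1}^{-q_k}$ and
$\alpha_{t+t'} = \alpha_t\alpha_{t'}$. The {\em diagram} of $t$ is the
graph whose vertices are the integers that occur as coordinates of $t$,
with one edge from $p_k$ to $q_k$ for each $k$.

\begin{lemma}\label{lem:diagram}
If the diagrams of $t$ and $t'$ are connected and have the same vertex
set, then $\alpha_t$ and $\alpha_{t'}$ are conjugate.
\end{lemma}

\begin{proof}
Certain changes of basis preserve the form of $\alpha_t$. Permuting
$x_2,\dots,x_n$ renumbers the edges. Replacing $x_k$ by $x_k^{-1}$
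reverses the $k$th edge. If $j \ne k$ and $q_k = p_j$, then replacing
$x_k$ by $x_kx_j$ changes the $k$th edge to $(p_k,q_j)$. Thus we may
slide an end of one edge along another edge.

Choose a root in the vertex set and a spanning tree. Slides turn the
tree into a star centered at the root, and further slides turn all
remaining edges into loops at the root. Up to numbering and
orientation, the result depends only on the vertex set and the root.
\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that $n \ge 3$, that $\phi:\Out(F_n) \to \Out(F_m)$ is a
homomorphism, and that $\phi(\rho_{12})$ acts trivially on
$H_1(F_m;\C)$. Then the image of $\phi$ has order at most two.
\end{prop}

\begin{proof}
All of $\SAut(F_n)$ maps into the kernel of
$\Out(F_m) \to GL(m,\Z)$, and this kernel is torsion free \cite{BT}.
The elements $\rho_{12}\eps_2\eps_3$ and $\eps_2\eps_3$ of
$\SAut(F_n)$ have order two, so both have trivial image. Their product
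is $\rho_{12}$. Hence $\phi$ kills every transvection.
\end{proof}

\section{Linear Representations of $\Aut(F_n)$}\label{sec:linear}

Throughout this section $n \ge 12$ and $V$ is a complex representation
of $\Aut(F_n)$ with $\dim V < 2^n-2$. We use the same symbol for an
automorphism and its image in $GL(V)$.

For $S \subset \Z$ with $1 \le |S| \le n$, let $T(S)$ be the trace of
$\alpha_t$ for any $t$ whose diagram is connected with vertex set $S$.
This is well defined by Lemma~\ref{lem:diagram}. In particular
$T(\{0\}) = \dim V$ and $T(\{0,-d\}) = \tr \rho_{21}^d$.

The $\alpha_t$ commute, so they can be put in triangular form
simultaneously. The diagonal entries are homomorphisms
$\chi_i: \Z^{2n-2} \to \C^*$, and
$\tr\alpha_{t+t'} = \sum_i \chi_i(t)\chi_i(t')$. Hence, whenever the
row index $t$ and the column index $t'$ range over finite subsets of
$\Z^{2n-2}$,
\begin{equation}\label{eq:rank}
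\operatorname{rank}\big(\tr \alpha_{t+t'}\big)_{t,t'} \le \dim V .
\end{equation}

\begin{lemma}\label{lem:add}
Suppose that $S \subset \Z$ has at most four elements and contains
$v+d$ and $v+2d$, where $v,d \in \Z$ and $d \ne 0$. Then
$T(S \cup \{v\}) = T(S)$.
\end{lemma}

\begin{proof}
We may assume $v \notin S$. Put $S' = S \cup \{v\}$ and $N = n-|S|$.
We choose rows and columns for (\ref{eq:rank}) as follows. In every row
index the first $|S|-1$ pairs form one fixed tree with vertex set $S$.
In every column index these pairs are $(0,0)$. Each of the other $N$
pairs is chosen independently from the list
\begin{align*}
&(v,v+d),\ (v+d,v),\ (v+d,v+d) &&\text{for a row},\\
&(d,0),\ (0,d),\ (0,0) &&\text{for a column}.
\end{align*}
Each of the last $N$ edges in the diagram of $t+t'$ has its ends in
$\{v,v+d,v+2d\}$, and at most one of its ends is $v$. The diagram is
therefore connected, with vertex set $S$ or $S'$. The choices for which
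a given edge avoids $v$ are marked by the entries $1$ of the invertible
matrix
\[
B = \begin{pmatrix} 1&0&0\\ 0&1&0\\ 1&1&1 \end{pmatrix}.
\]
So the matrix in (\ref{eq:rank}) is
$T(S')J + (T(S)-T(S'))B^{\otimes N}$, where all entries of $J$ are $1$.
If $T(S) \ne T(S')$, its rank is at least $3^N-1 \ge 3^{n-4}-1$. This
exceeds $2^n$ for $n \ge 12$, contradicting (\ref{eq:rank}).
\end{proof}

\begin{lemma}\label{lem:square}
The square of every transvection acts unipotently on $V$.
\end{lemma}

\begin{proof}
Fix $d \ge 1$, and suppose that
$0 \in S \subset \{0,\pm d,\pm 2d\}$. If $d \in S$, then
Lemma~\ref{lem:add} allows us to adjoin $-d$, $2d$ and $-2d$ in turn
without changing $T(S)$. The case $-d \in S$ is symmetric. In both
cases $T(S) = T(\{0,\pm d,\pm 2d\})$. In the same way, if
$\{0\} \ne S \subset \{0,\pm 2d\}$ then
\[
T(S) = T(\{0,\pm 2d\}) = T(\{0,-2d\}) = \tr\rho_{21}^{2d}.
\]

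Now apply (\ref{eq:rank}) with $t = (0,dq_k)_k$ and
$t' = (0,-dq'_k)_k$, where $q$ and $q'$ range over $\{0,1,2\}^{n-1}$.
The diagram of $t+t'$ is connected, since every edge begins at $0$. By
the first paragraph the matrix is
\[
(\dim V - \tr\rho_{21}^{2d})\,I + C,
\]
where the $(q,q')$ entry of $C$ is $\tr\rho_{21}^{2d}$ if
$q \equiv q' \pmod 2$ and is $T(\{0,\pm d,\pm 2d\})$ otherwise. The
rank of $C$ is at most $2^{n-1}$, and $3^{n-1}-2^{n-1} > \dim V$. So
the coefficient of $I$ vanishes. Thus every positive power of
$\rho_{21}^2$ has trace $\dim V$, and all eigenvalues of $\rho_{21}^2$
equal $1$.
\end{proof}

It remains to exclude the eigenvalue $-1$. We use two facts about
$SL(n,\Z/2)$ for $n \ge 5$. First, by Steinberg's theorem
\cite[\S 9]{Mi} it is presented by generators $r_{ij}$, $i \ne j$, and
relations
\begin{equation}\label{eq:steinberg}
\begin{gathered}
r_{ij}^2 = 1, \qquad
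[r_{ij},r_{jk}] = r_{ik} \quad (i \ne k), \\
[r_{ij},r_{pk}] = 1 \quad (j \ne p,\ i \ne k).
\end{gathered}
\end{equation}
Second, its non-trivial complex representations have dimension at
least $2^n-2$ \cite{TZ}.

\bigskip
\noindent
{\bf Theorem~\ref{thm:unip}.}
{\em Suppose that $n \ge 12$ and that $V$ is a complex representation
of $\Aut(F_n)$ with $\dim V < 2^n-2$. Then every transvection acts
unipotently on $V$.}

\begin{proof}
Let $r_{ij}$ and $l_{ij}$ be the semisimple parts of $\rho_{ij}$ and
$\lambda_{ij}$ in $GL(V)$. Their squares are trivial by
Lemma~\ref{lem:square}, and for fixed $j$ they all commute. We must
show that $r_{ij} = 1$. Conjugation by a permutation of the basis
permutes the indices, so whatever we prove about the index $1$ holds
for every index.

\medskip
\noindent{\bf Step 1: ($r_{ij}l_{ij}$ does not depend on $i$.)}
Taking the semisimple part of $\alpha_t$ defines a representation of
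$E = (\Z/2)^{2n-2}$ on $V$. Let $K \subset E$ be the subgroup defined
by $p_k = q_k$ for all $k$. Its standard generators act as the elements
$r_{k1}l_{k1}$.

An element of $E \setminus K$ is represented by some
$t \in \{0,1\}^{2n-2}$ whose diagram is connected with vertex set
$\{0,1\}$. So the trace function is constant on $E \setminus K$, and it
is the sum of a constant and a function supported on $K$. It follows
that the multiplicity in $V$ of a non-trivial character $\chi$ of $E$
depends only on $\chi|_K$.

Suppose that the $r_{k1}l_{k1}$ are not all equal. Then some $\chi$
occurring in $V$ takes both values $\pm 1$ on the standard generators
of $K$. Permuting the indices $2,\dots,n$ shows that at least $n-1$
non-trivial characters of $K$ occur. Each has $2^{n-1}$ extensions to
$E$, and all of these occur. This gives $\dim V \ge (n-1)2^{n-1}$, a
contradiction. We may therefore write $c_j = r_{ij}l_{ij}$.

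\medskip
\noindent{\bf Step 2: (Conjugation formulas.)}
Let $D$ be the abelian group generated by $c_1$ and the $r_{p1}$. Fix
distinct $i,j \ge 2$, and let $\delta$ be $\rho_{ij}$ or
$\lambda_{ij}$. For $p \notin \{1,i,j\}$ the element $\delta$ commutes
with $r_{p1}$ and $l_{p1}$, and hence with $c_1$. By
Lemma~\ref{lem:relations}(3) it commutes with one of $r_{i1}$ and
$l_{i1}$, and hence with both. The same lemma gives
\[
\rho_{ij}^{-1} r_{j1} \rho_{ij} = r_{i1}r_{j1}, \qquad
\lambda_{ij}^{-1} r_{j1} \lambda_{ij} = c_1l_{i1}l_{j1}
= c_1r_{i1}r_{j1}.
\]
In particular $\delta^2$ centralizes $D$. The unipotent part of
$\delta$ is the unipotent square root of $\delta^2$. It is a polynomial
in $\delta^2$, so it also centralizes $D$. Thus $r_{ij}$ and $l_{ij}$
act on $D$ as $\rho_{ij}$ and $\lambda_{ij}$ do. We conclude that
$r_{ij}$ and $c_j$ commute with $c_1$ and with $r_{p1}$ for all
$p \ne j$, and that
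\begin{equation}\label{eq:conj}
r_{ij}r_{j1}r_{ij} = r_{i1}r_{j1}, \qquad c_jr_{j1}c_j = c_1r_{j1}.
\end{equation}

\medskip
\noindent{\bf Step 3: (The $r_{ij}$ are trivial.)}
By Step 2 and the symmetry of the indices, the $r_{ij}$ satisfy all the
relations (\ref{eq:steinberg}). They define a representation of
$SL(n,\Z/2)$ on $V$. Since $\dim V < 2^n-2$, this representation is
trivial.
\end{proof}

\section{Representations on the Homology of $F_m$}\label{sec:homology}

Transvections act unipotently on all tensor powers of $H_1(F_n;\C)$, so
Theorem~\ref{thm:unip} leaves many possibilities. In this section we
show that far fewer can arise from a homomorphism to $\Out(F_m)$. We
assume $m \ge 2$.

We need the disintegration theorem of Feighn and Handel, and we state
only the part that we use. In their notation the group $\mathcal D$
below is $\mathcal D(\phi)$ and the maps $h$ are the maps
$f_{\mathbf a}$.

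\begin{thm}[Feighn and Handel {\cite[\S 6 and Theorem 7.2]{FeH}}]
\label{thm:FeH}
Let $A$ be an abelian subgroup of $\Out(F_m)$. There are a finite graph
$\Gamma$ with fundamental group identified with $F_m$, subgraphs
$\emptyset = \Gamma_0 \subset \dots \subset \Gamma_s = \Gamma$, a
cellular map $f:\Gamma \to \Gamma$ preserving each $\Gamma_r$, and a
subgroup $\mathcal D \subset \Out(F_m)$, such that the following hold.
\begin{enumerate}
\item $A \cap \mathcal D$ has finite index in $A$.
\item $\mathcal D$ is generated by classes of homotopy equivalences
$h:\Gamma \to \Gamma$ of the following form. For each $r$ there is an
integer $a_r \ge 0$ such that, for every edge $e$ of $\Gamma_r$ not in
$\Gamma_{r-1}$, the path $h(e)$ is homotopic rel endpoints to
$f^{a_r}(e)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:dependent}
Suppose that $\theta,\psi \in \Out(F_m)$ commute, and that they act by
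scalars $\mu$ and $\nu$ on a composition factor of the
$\langle\theta,\psi\rangle$-module $H_1(F_m;\C)$. Then
$\mu^a = \nu^b$ for some integers $a$ and $b$, not both zero.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:FeH} to $A = \langle\theta,\psi\rangle$. The
cellular chain group $C_1(\Gamma;\C)$ is filtered by the subspaces
$C_1(\Gamma_r;\C)$. Refine this filtration to a complete flag invariant
under $f_*$. A generator $h$ acts on $C_1(\Gamma_r,\Gamma_{r-1};\C)$ as
$f_*^{a_r}$. So it preserves the flag, and each of its diagonal entries
is a power of the corresponding entry of $f_*$.

Intersect the flag with $H_1(\Gamma;\C) \subset C_1(\Gamma;\C)$. This
gives a composition series for $\mathcal D$ whose factors are one
dimensional, and $\mathcal D$ acts on each factor through a cyclic
group. For some $N \ge 1$ both $\theta^N$ and $\psi^N$ lie in
$\mathcal D$. By the Jordan--H\"older theorem they act by $\mu^N$ and
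$\nu^N$ on one of these factors. Hence $\mu^N$ and $\nu^N$ lie in a
common cyclic subgroup of $\C^*$.
\end{proof}

For the rest of this section $n \ge 12$, the group $\Aut(F_n)$ acts on
$V = H_1(F_m;\C)$ through a homomorphism to $\Out(F_m)$, and
transvections act unipotently.

\begin{lemma}\label{lem:commuting}
The involutions $\eps_1\eps_2$ and $\eps_3\eps_4$ have no common
$(-1)$-eigenvector in $V$.
\end{lemma}

\begin{proof}
Let $P$ be generated by the four transvections with indices in
$\{1,2\}$, and $P'$ by the four with indices in $\{3,4\}$. These groups
commute. By Lemma~\ref{lem:relations}(2) they contain $\eps_1\eps_2$
and $\eps_3\eps_4$ respectively. If the lemma fails, then the two
involutions have a common $(-1)$-eigenvector in some composition factor
of the $(P \times P')$-module $V$. This factor is $U \otimes U'$, where
$U$ and $U'$ are non-trivial irreducible representations of $P$ and
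$P'$.

Some transvection $\tau \in P$ acts on $U$ as a non-trivial unipotent
element. By Burnside's theorem the image of $P$ spans
$\operatorname{End}(U)$, so there is $\theta \in P$ with
$\tr_U(\theta\tau) \ne \tr_U(\theta)$. Thus
\[
p(k) = \tr_U(\theta\tau^k)
\]
is a non-constant polynomial in $k$. The same argument shows that the
traces of $P'$ on $U'$ are unbounded. So we can fix $\psi \in P'$
having an eigenvalue $\nu$ on $U'$ with $|\nu| > 1$.

Let $\Lambda_N$ be the set of eigenvalues on $U$ of the elements
$\theta\tau^k$ with $1 \le k \le N$. We claim that
$|\Lambda_N| = O(\log N)$. The number $\nu$ and all
$\mu \in \Lambda_N$ are eigenvalues of matrices in $GL(m,\Z)$, so they
are algebraic units of degree at most $m$.
Corollary~\ref{cor:dependent}, applied to $\theta\tau^k$ and $\psi$,
gives a relation $\mu^a = \nu^b$. Here $a \ne 0$, because $|\nu|>1$.
Put
\[
e(\mu) = b/a = \log|\mu| / \log|\nu| .
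\]
The matrices of $\theta\tau^k$ and its inverse have entries polynomial
in $k$. Hence $|e(\mu)| = O(\log N)$, uniformly for
$\mu \in \Lambda_N$.

Suppose that $\mu,\mu' \in \Lambda_N$ and $|e(\mu)-e(\mu')| \le 1$.
For every automorphism $\gamma$ of the field of algebraic numbers,
\[
|\gamma(\mu/\mu')| = |\gamma(\nu)|^{e(\mu)-e(\mu')}
\le \max\big(|\gamma(\nu)|,\,|\gamma(\nu)|^{-1}\big).
\]
So $\mu/\mu'$ is an algebraic integer of degree at most $m^2$ whose
conjugates are bounded in terms of $\nu$ alone. There are only finitely
many such numbers. Thus the number of $\mu \in \Lambda_N$ with $e(\mu)$
in a given interval of length one is bounded independently of $N$ and
of the interval. This proves the claim.

Each of $p(1),\dots,p(N)$ is a sum of $\dim U \le m$ elements of
$\Lambda_N$. So these numbers take $O((\log N)^m)$ distinct values. But
a non-constant polynomial takes at least $N/\deg p$ distinct values on
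$\{1,\dots,N\}$. For large $N$ this is a contradiction.
\end{proof}

Let $H = H_1(F_n;\C)$, on which $W_n$ acts by signed permutation
matrices.

\begin{prop}\label{prop:standard}
As a representation of $W_n^+$, the space $V$ is the direct sum of $a$
copies of $H$ and $b$ copies of the trivial representation, for some
$a,b \ge 0$. If $a = 0$ then $\rho_{12}$ acts trivially on $V$.
\end{prop}

\begin{proof}
For $I \subset \{1,\dots,n\}$ let $V_I$ be the subspace on which
$\eps_i = -1$ for $i \in I$ and $\eps_i = 1$ for $i \notin I$. Then
$V = \bigoplus_I V_I$, and the symmetric group $S_n$ permutes the
summands. If $2 \le |I| \le n-2$, we can permute the indices so that
$I \cap \{1,2,3,4\} = \{1,3\}$. Hence $V_I = 0$ by
Lemma~\ref{lem:commuting}.

Write $V = V' \oplus V''$, where $V'$ is the sum of the $V_I$ with
$|I| \le 1$ and $V''$ is the sum of those with $|I| \ge n-1$. Since
$\rho_{12}$ commutes with $\eps_3,\dots,\eps_n$, it maps $V_I$ into the
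sum of those $V_J$ for which $J$ and $I$ agree outside $\{1,2\}$. So
$V'$ and $V''$ are invariant under $\rho_{12}$, and therefore under
$\Aut(F_n)$.

Let $U$ be either $V'$ or $V'' \otimes \det$. Then
\[
U = U_\emptyset \oplus U_{\{1\}} \oplus \dots \oplus U_{\{n\}},
\]
and $\rho_{12}$ is unipotent on $U$. Let $u \in GL(U)$ be its unique
unipotent square root. Since $\eps_2$ inverts $\rho_{12}$, it inverts
$u$, and $\rho_{12}\eps_2 = u\eps_2u^{-1}$. By
Lemma~\ref{lem:relations}(1), $\sigma_{12}$ and $\eps_2$ are conjugate
in $GL(U)$. So the $(-1)$-eigenspace of $\sigma_{12}$ has dimension
$\dim U_{\{2\}}$.

Now $\sigma_{12}$ interchanges $U_{\{1\}}$ and $U_{\{2\}}$, and this
already accounts for a $(-1)$-eigenspace of that dimension. Hence
$\sigma_{12}$ acts trivially on $U_\emptyset$ and on $U_{\{k\}}$ for
$k \ge 3$. It follows that $S_n$ acts trivially on $U_\emptyset$ and
that the stabilizer of $k$ in $S_n$ acts trivially on $U_{\{k\}}$. So
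as a representation of $W_n$, the space $U$ is a sum of trivial
representations and $\dim U_{\{1\}}$ copies of $H$. The first assertion
follows, because $\det$ is trivial on $W_n^+$.

If $a = 0$ then $\eps_2$ acts as a scalar on each of $V'$ and $V''$.
It then both commutes with $\rho_{12}$ and inverts it. So $\rho_{12}$
is unipotent with trivial square, and is therefore trivial.
\end{proof}

\section{Homomorphisms to $\Out(F_m)$}\label{sec:graphs}

We begin with two lemmas on finite group actions. In both, $X$ is a
finite connected graph whose vertices have valence at least three, and
groups act by graph automorphisms. Chains and homology have complex
coefficients.

\begin{lemma}\label{lem:five}
Suppose that $E = \langle g\rangle \times \langle h\rangle
\cong (\Z/5)^2$ acts on $X$ and that $(g-1)(h-1) = 0$ on $H_1(X)$. Then
every edge of $X$ is fixed pointwise by $g$ or by $h$.
\end{lemma}

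\begin{proof}
No edge is inverted, because $E$ has odd order. The subgroups of $E$
that contain neither $g$ nor $h$ are $L_0 = 1$ and
$L_i = \langle gh^i\rangle$ for $1 \le i \le 4$. Let $v_i$ and $e_i$ be
the numbers of orbits of vertices and of edges with stabilizer $L_i$.
Put $v = v_1+\dots+v_4$ and $e = e_1+\dots+e_4$. We must show that
$e_0 = e = 0$.

For $i \ge 1$, a character of $E$ with kernel $L_i$ is non-trivial on
both $g$ and $h$. It occurs in neither $H_0(X)$ nor $H_1(X)$, so it has
the same multiplicity in $C_0(X)$ as in $C_1(X)$. That is,
$v_0+v_i = e_0+e_i$. Summing over $i$ gives
\begin{equation}\label{eq:euler}
4v_0 + v = 4e_0 + e .
\end{equation}

Give weight $3$ to each orbit of half-edges with trivial stabilizer,
and weight $1$ to each orbit with stabilizer $L_i$ for some $i \ge 1$.
The total weight is $6e_0+2e$. A vertex orbit with trivial stabilizer
is incident to at least three orbits of weight $3$. A vertex orbit with
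stabilizer $L_i$, $i \ge 1$, is incident either to an orbit of weight
$3$ or to at least three orbits of weight $1$. Hence
$9v_0+3v \le 6e_0+2e$. Combined with (\ref{eq:euler}) this gives
\[
9e_0 + \tfrac94 e = 9v_0 + \tfrac94 v \le 6e_0 + 2e,
\]
and so $e_0 = e = 0$.
\end{proof}

\begin{lemma}\label{lem:stabilizers}
Suppose that $n \ge 12$, that $A = A_{n+1}$ acts on $X$, and that
$(g-1)(h-1) = 0$ on $H_1(X)$ for all disjoint $5$-cycles $g$ and $h$.
Then no edge is inverted, and the stabilizer of each vertex or edge is
either $A$ or the stabilizer in $A$ of one of the $n+1$ letters.
\end{lemma}

\begin{proof}
Let $L$ be the pointwise stabilizer of an edge, and suppose that
$L \ne A$. Then some $5$-cycle is not in $L$. By Lemma~\ref{lem:five}
every $5$-cycle disjoint from it is in $L$. So $L$ contains the
alternating group $\Alt(\Omega)$ on a set $\Omega$ of at least
$n-4 \ge 8$ letters. Choose such a set $\Omega$ as large as possible.

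Suppose that two letters $y$ and $z$ lie outside $\Omega$. Choose
disjoint $5$-cycles, one on $y$ and four letters of $\Omega$, and the
other on $z$ and four letters of $\Omega$. One of them, say the first,
is in $L$. As $\Alt(\Omega)$ is a maximal subgroup of
$\Alt(\Omega \cup \{y\})$, the latter group lies in $L$. This
contradicts the choice of $\Omega$. Hence $|\Omega| = n$.

Thus every edge, and so every vertex, is fixed pointwise by the
stabilizer of some letter. The lemma follows, since this subgroup is
maximal in $A$ and has index greater than two.
\end{proof}

\noindent
{\bf Theorem~\ref{thm:main}.}
{\em Suppose that $n \ge 12$. There is a homomorphism
$\phi: \Out(F_n) \to \Out(F_m)$ whose image has more than two elements
if and only if $m = n$ or $m \ge 2^n - 2$.}

\begin{proof}
For $m = n$ take the identity. F for $m \ge 2^n-2$, consider the graph
with two vertices joined by $m+1$ edges. Let $GL(n,\Z/2)$ permute
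$2^n-1$ of the edges as it permutes the non-zero vectors, and fix the
other edges. The action on homology is faithful. So $GL(n,\Z/2)$, which
is a quotient of $\Out(F_n)$, embeds in $\Out(F_m)$.

Conversely, suppose that $m < 2^n-2$ and that the image of $\phi$ has
more than two elements. Then $m \ge 2$, and we will show that $m = n$.
Let $V = H_1(F_m;\C)$. By Theorem~\ref{thm:unip} transvections act
unipotently on $V$. By Propositions~\ref{prop:standard}
and~\ref{prop:criterion} there is an isomorphism of $W_n^+$-modules
\begin{equation}\label{eq:V}
V \cong H^{\oplus a} \oplus \C^{b}, \qquad a \ge 1 .
\end{equation}
It is enough to prove that $a = 1$ and $b = 0$.

The graph with two vertices joined by $n+1$ edges has automorphism
group $S_{n+1} \times \langle\Delta\rangle$, where $\Delta$ reverses
every edge. Orient the edges $y_1,\dots,y_{n+1}$ in the same direction
and put $x_i = y_iy_{n+1}^{-1}$. This identifies the automorphism group
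with a subgroup of $\Out(F_n)$. The subgroup $S_n$ permutes the basis,
and $\Delta$ is the class of $\eps_1\cdots\eps_n$. Put
\[
\xi = \begin{cases} \Delta & \text{if $n$ is even},\\
\Delta\sigma_{12} & \text{if $n$ is odd}. \end{cases}
\]
Let $A = A_{n+1}$, let $G = \langle A,\xi\rangle$, and let
$G_0 = \langle A_n,\xi\rangle$. Then $G/A$ has order two, and we write
$\eta$ for its non-trivial character. The choice of $\xi$ ensures that
$G_0$ lies in the image of $W_n^+$.

Let $R$ be the standard $n$-dimensional representation of $S_{n+1}$,
viewed as a representation of $G$ by projection. Its restriction to
$S_n$ is the permutation representation on $\C^n$. Since $\Delta$ acts
on $H$ as $-1$, equation (\ref{eq:V}) gives
\begin{equation}\label{eq:V0}
V \cong (R \otimes \eta)^{\oplus a} \oplus \C^b
\qquad \text{as $G_0$-modules.}
\end{equation}

By the realization theorem of Culler \cite{Cu} and Zimmermann
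\cite{Zi}, the finite group $\phi(G)$ is induced by a group of
automorphisms of a finite connected graph $X$ of rank $m$. After
pruning trees and erasing vertices of valence two, we may assume that
all valences are at least three. Thus $G$ acts on $X$ and
$H_1(X) \cong V$. Any pair of disjoint $5$-cycles $g,h \in A$ is
conjugate to a pair in $A_n$. So $(g-1)(h-1) = 0$ on $V$ by
(\ref{eq:V}), and Lemma~\ref{lem:stabilizers} applies.

Let $Y$ be the subgraph fixed pointwise by $A$. We regard it also as a
subgraph of the connected graph $Q = X/A$. The group $G/A$ acts on the
pair $(Q,Y)$. The stabilizer in $A$ of a point of $X \setminus Y$
determines a letter, and this gives a $G$-equivariant homeomorphism
\[
X \setminus Y \cong \{1,\dots,n+1\} \times (Q \setminus Y).
\]
In particular $Y$ is non-empty, because $X$ is connected. Splitting
the chain complex of $X$ into its $A$-isotypic parts, we obtain
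$C_*(X) \cong C_*(Q) \oplus \big(R \otimes C_*(Q,Y)\big)$. Hence
\begin{equation}\label{eq:VX}
V \cong H_1(Q) \oplus \big(R \otimes H_1(Q,Y)\big)
\qquad \text{as $G$-modules.}
\end{equation}

As a $G_0$-module $R = \C \oplus R_0$, where $R_0$ has dimension $n-1$
and remains irreducible on $A_n$. In particular $R_0$ and
$R_0 \otimes \eta$ are not isomorphic. Compare (\ref{eq:V0}) with
(\ref{eq:VX}), first for the summands of dimension $n-1$ and then for
those of dimension one. We find that
\[
H_1(Q,Y) \cong \eta^{\oplus a} \qquad\text{and}\qquad
H_1(Q) \cong \C^b
\]
as representations of $G/A$. So the middle map of the exact sequence
\[
0 \to H_1(Y) \to H_1(Q) \to H_1(Q,Y) \to \widetilde H_0(Y) \to 0
\]
is zero. Therefore $H_1(Y) \cong \C^b$ and
$H_0(Y) \cong \C \oplus \eta^{\oplus a}$.

The second isomorphism shows that $G/A$ is transitive on the components
of $Y$. Since $a \ge 1$, there are exactly two components, they are
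interchanged by $\xi$, and $a = 1$. But $\xi$ acts trivially on
$H_1(Y)$, so both components are trees and $b = 0$. Thus $m = n$.
\end{proof}

\end{document}
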